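\documentclass[10pt]{amsart}

\usepackage{mathtools,amssymb,amsfonts,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\one}{\boldsymbol{1}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ball}{\mathsf{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PGD}{P_{\mathrm{GD}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\err}{err}

\AtBeginDocument{\pagestyle{plain}}

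\begin{document}

\title{The mixing threshold of the hard-core model\\ on random regular graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glauber dynamics for the hard-core model on a random $\Delta$-regular graph was known to mix rapidly for activities up to about $1/(2\sqrt\Delta)$, and was conjectured to do so up to the reconstruction threshold $(\log\Delta)^{2+o(1)}$. We show that the true threshold is $1+o_\Delta(1)$. For every $\delta>0$ and all large $\Delta$, with high probability the mixing time is $O(n\log n)$ if $\lambda\le1-\delta$ and exponential in $n$ if $\lambda\ge1+\delta$. The upper bound comes from a bootstrap: on a locally tree-like graph with a positive Bethe Hessian, a Poincar\'e inequality with an arbitrary constant forces a covariance bound that does not depend on that constant.
\end{abstract}

\maketitle

\section{Introduction}

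Glauber dynamics samples from a spin system by refreshing one random coordinate at a time, and the basic question about it is for which parameters it forgets its initial state quickly. We study this question for the \emph{hard-core model}. Given a graph $G=(V,E)$ on $n$ vertices and an activity $\lambda>0$, this model gives each independent set $\sigma$ the probability
\[
\mu_{G,\lambda}(\sigma)=\frac{\lambda^{|\sigma|}}{Z_G(\lambda)},\qquad Z_G(\lambda)=\sum_{\sigma}\lambda^{|\sigma|}.
\]

Over all graphs of maximum degree $\Delta$, the answer is the tree uniqueness threshold $\lambda_c(\Delta)\sim e/\Delta$. Below it the mixing time is $O(n\log n)$~\cite{ALO,CLV}, and above it random regular bipartite graphs have exponentially small bottlenecks~\cite{MWW,GSV}.

A uniformly random $\Delta$-regular graph behaves much better. Chen, Chen, Chen, Yin, and Zhang~\cite{CCCYZ} proved a mixing time of $O_{\Delta,\lambda}(n^2)$ for $\lambda<1/(2\sqrt{\Delta-1}-1)$, using only the least adjacency eigenvalue. G\"obel, Jenssen, Michelen, Pappik, Perkins, and Schiller~\cite{GJMPPS} then gave a short proof through a Bochner-type inequality. Both papers record the conjecture that rapid mixing continues up to the reconstruction threshold $\lambda_r(\Delta)=(\log\Delta)^{2+o(1)}$~\cite{BST}. Chen, Wang, and Zhang~\cite{CWZ} have since shown, by way of zero-freeness, that $Z_G(\lambda)$ can be approximated efficiently throughout the replica symmetric phase. Their result does not concern the dynamics, and to our knowledge activities of order $\Delta^{-1/2}$ have remained the limit for rapid mixing.

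We show that for large $\Delta$ the transition happens at $\lambda=1+o_\Delta(1)$. This extends the known range by a factor of about $2\sqrt\Delta$, gives the optimal order of the mixing time in that range, and disproves the conjecture. The independent sets sampled at constant activity have density $(1+o_\Delta(1))\log\Delta/\Delta$, twice the density reached in~\cite{CCCYZ,GJMPPS}.

The value $1$ has a simple heuristic explanation. The largest independent sets of $G$ have density about $2\log\Delta/\Delta$. Started from one of them, the chain soon keeps only a fraction $\lambda/(1+\lambda)$ of its vertices. If $\lambda>1$, the remaining set has density above $\log\Delta/\Delta$ and blocks almost every other vertex, so the chain is trapped. Rare traps of this kind are familiar from spin glasses and the Potts model~\cite{BAJ,CGGRSV}. Most of our work goes into showing that nothing else slows the chain down.

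The proof of the upper bound follows the localization process that underlies field dynamics~\cite{CFYZ,CE}, in which the occupied vertices are revealed one by one. Covariance bounds along this process imply functional inequalities~\cite{CE}. If the bounds fail with small probability, one still gets a weak Poincar\'e inequality, as observed by Huang, Mohanty, Rajaraman, and Wu~\cite{HMRW}. Our main new tool, Lemma~\ref{lem:bethe}, goes in the opposite direction. It turns a weak Poincar\'e inequality with \emph{any} constant into a covariance bound governed by the Hessian of the Bethe free energy. The trickle-down equation of~\cite{AKV,CCCYZ} lets us raise the activity slightly at the price of a worse covariance bound, and Lemma~\ref{lem:bethe} then restores the original bound. Repeating these two steps carries us up to $\lambda$.

For this to work, the Bethe Hessian must be positive at every approximate solution of the Bethe equations on the graphs met by the process. We prove this in Section~\ref{sec:bethe}, which is where the threshold $1$ enters. We then deduce that the solution is unique, in the spirit of Watanabe and Fukumizu~\cite{WF}. Uniqueness controls the locally stationary distributions of the chain (in the sense of~\cite{LMRRW}), and this allows arbitrary initial states. The required properties of the random graph are checked by planting~\cite{AC}.

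\subsection*{Main results}

One step of the Glauber dynamics $\PGD$ picks a uniformly random vertex $v$ and removes it from the current set. If no neighbor of $v$ is occupied, it then adds $v$ with probability $\lambda/(1+\lambda)$. The mixing time $\Tmix(\PGD)$ is the least $t$ such that $d_{\mathrm{TV}}(\PGD^t(\sigma,\cdot),\mu_{G,\lambda})<1/4$ for every $\sigma$. ``With high probability'' refers to $n\to\infty$ with $\Delta$ and $\lambda$ fixed.

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1)$ there are $\Delta_0$ and $c>0$ such that the following holds for all $\Delta\ge\Delta_0$ and $\lambda>0$. If $G$ is a uniformly random $\Delta$-regular graph on $n$ vertices, then with high probability
\begin{enumerate}[(a)]
\item $\Tmix(\PGD)\le C(\Delta,\lambda)\,n\log n$ if $\lambda\le1-\delta$;
\item $\Tmix(\PGD)\ge\exp(cn\log\Delta/\Delta)$ if $\lambda\ge1+\delta$.
\end{enumerate}
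\end{theorem}

The order $n\log n$ is optimal~\cite{HS}. The theorem does not cover small degrees or the window $\lambda=1\pm o_\Delta(1)$. It also leaves open whether the chain started from the empty set converges quickly for $1<\lambda<\lambda_r(\Delta)$.

Part (a) comes from a log-Sobolev inequality. Write $\sigma_v=\one_{v\in\sigma}$. For a hard-core measure $\mu$ with vertex activities $\lambda_v$, let $L=\sum_vL_v$ generate the continuous-time chain in which an occupied vertex is removed at rate $1$, and a vertex $v$ that can be added is added at rate $\lambda_v$. Its Dirichlet form is
\[
\cE(f)=\langle f,-Lf\rangle_\mu=\sum_v\cE_v(f),\qquad \cE_v(f)=\E_\mu\bigl[\sigma_v\,(f(\sigma)-f(\sigma\setminus\{v\}))^2\bigr].
\]

\begin{theorem}\label{thm:lsi}
Let $\delta\in(0,1)$, let $\Delta\ge\Delta_0(\delta)$, and let $0<\lambda\le1-\delta$. There is $C=C(\Delta,\lambda)$ such that, with high probability, $\mu=\mu_{G,\lambda}$ satisfies $\Ent_\mu(f^2)\le C\,\cE(f)$ for all $f$.
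\end{theorem}

Part (b) comes from a bottleneck.

\begin{theorem}\label{thm:slow}
Let $\delta\in(0,1)$ and $\Delta\ge\Delta_0(\delta)$. With high probability there are a set $S\subseteq V$ and an integer $k$ such that, for every $\lambda\ge1+\delta$, the measure $\mu=\mu_{G,\lambda}$ satisfies
\[
0<\mu(|\sigma\cap S|=k)\le e^{-cn\log\Delta/\Delta}\,\min\bigl\{\mu(|\sigma\cap S|<k),\ \mu(|\sigma\cap S|>k)\bigr\},
\]
where $c=c(\delta)>0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The operator $\PGD$ is positive semidefinite and has Dirichlet form $\cE(f)/((1+\lambda)n)$. By Theorem~\ref{thm:lsi} its log-Sobolev constant is $\Omega(1/n)$, so its mixing time is $O(n\log\log(1/\min_\sigma\mu(\sigma)))=O(n\log n)$~\cite{DSC}. For (b), one step changes $|\sigma\cap S|$ by at most one. One of the two events on the right in Theorem~\ref{thm:slow} has measure at most $1/2$, and the stationary flow out of it is at most $\mu(|\sigma\cap S|=k)$. The bottleneck bound~\cite[Theorem~7.4]{LP} gives (b), after decreasing $c$.
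\end{proof}

\section{Proof of Theorem~\ref{thm:lsi}}

\subsection{Typical subgraphs and localization}

Fix a sufficiently small $\eps=\eps(\delta)>0$ and put
\[
p=\tfrac12-2\eps,\qquad \bar\lambda=\frac p{1-p}\in(1-\delta,1),\qquad\gamma=\eps^4 .
\]
Take $D_0$ large in terms of $\eps$, and $\Delta$ large in terms of $D_0$. In this section the constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $\eps$. The constants $C,c>0$ may also depend on $\Delta$ and $\lambda$, and on any subscript they carry. The symbol $o(\cdot)$ refers to $n\to\infty$ and is uniform over the graphs and states considered.

We write $\Gamma(X)$ for the set of vertices with a neighbor in $X$, $\Gamma[X]=X\cup\Gamma(X)$, and $\ball(v,R)$ for the ball of radius $R$, viewed as an induced subgraph. The number of edges inside $X$ is $e(X)$, and $e(X,Y)$ counts the adjacent pairs in $X\times Y$.

Let $g=\lfloor\log\log n\rfloor$. Call $G$ \emph{sparse} if every ball of radius $2g$ contains at most one cycle, all but $\sqrt n$ balls of radius $g$ are trees, and $e(Z)\le1.1|Z|$ whenever $|Z|\le n\Delta^{-12}$. Standard first moment bounds show that $G$ is sparse with high probability. For the last property, the expected number of violating $k$-sets in the configuration model is at most
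\begin{equation}\label{eq:sparse}
(en/k)^k(1.5\Delta k/n)^{1.1k}\le\bigl(5\Delta^{1.1}(k/n)^{0.1}\bigr)^k .
\end{equation}
Except in Section~\ref{sec:random}, $G$ is a fixed sparse graph and $n$ is large.

\begin{definition}
A set $U\subseteq V$ of size $N\ge n/\Delta$ is \emph{typical} if there is $D\in[D_0,2\Delta]$ such that the following hold in $H=G[U]$, with $q=D/N$ and $\eta=D^{-\gamma}$.
\begin{enumerate}[(T1)]
\item $e(Z)\le1.1|Z|$ whenever $|Z|\le ND^{-12}$.
\item $\bigl|e(X,Y)-q|X||Y|\bigr|\le\eta q|X||Y|+\eta^{-4}(|X|+|Y|)$ for all $X,Y$.
\item Call $v$ \emph{irregular} if $|\deg v-D|>\eta D$. The sum of $1+\deg v$ over irregular $v$ is at most $ND^{-20}$.
\item $e(Z)\ge\eps^2\log D\cdot\bigl(|Z|-\lceil(2+\eps)q^{-1}\log D\rceil\bigr)$ for all $Z$.
\item Let $n_i(T)$ count the vertices with exactly $i$ neighbors in $T$. If $ND^{-15}\le|T|\le(1-2\eps)q^{-1}\log D$, then $n_0(T)\le2Ne^{-q|T|}$ and $n_1(T)\ge(1-\eta)D|T|e^{-q|T|}$.
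\end{enumerate}
\end{definition}

Let $t_*=\log(2\Delta)$, and fix $\eta_0>0$ with $2\eta_0\le(2\Delta)^{-\gamma}$ and $\lambda e^{2\eta_0}\le\bar\lambda$. A \emph{state} is a triple $(U,t,a)$ with $U\subseteq V$, $t\in[0,t_*]$ and $a\in[-\eta_0,\eta_0]^V$. Its measure $\mu^a_{U,t}$ is the hard-core model on $G[U]$ with activities $\lambda_v=\lambda e^{a_v-t}$. Put $b=\frac12\lambda e^{-t_*-1}(1-\bar\lambda)^\Delta$. In every state, each $v\in U$ is occupied with probability in $[b,p]$, even after conditioning on spins outside $\Gamma[v]$. We write $m^\nu$ and $\Cov(\nu)$ for the mean and covariance matrix of $(\sigma_v)$ under a measure $\nu$. Unmarked norms are Euclidean, $L^2(\mu)$, or operator norms.

The \emph{localization process} started from $(U,t,a)$ draws $\sigma\sim\mu^a_{U,t}$ and reveals each element of $\sigma$ at an independent time $t+\mathrm{Exp}(1)$. Let $S_s$ be the set revealed by time $s$, and let $U_s=U\setminus\Gamma[S_s]$. The law $\mu_s$ of $\sigma$ given the history up to time $s$ is that of the union of $S_s$ and a sample from $\mu^a_{U_s,s}$. Thus $(U_s)$ is a Markov process. Define
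\[
\beta^a(U,t)=\P\bigl(U_s\text{ is not typical for some }s\in[t,t_*]\bigr).
\]
Then $\beta^a(U_s,s)$ is a supermartingale, and $\beta^a(U,t)<1$ implies that $U$ is typical.

\subsection{The Bethe equations on a typical graph}\label{sec:bethe}

Let $H=G[U]$. For $m\in[0,\frac12)^U$ put $r_v=m_v/(1-m_v)$ and $\rho_{uv}=\sqrt{r_ur_v}$. When $m_v>0$, put
\[
\theta_v(m)=\log r_v-\sum_{u\sim v}\log\Bigl(1-\frac{m_u}{1-m_v}\Bigr).
\]
On a tree, the marginals of the hard-core model satisfy the \emph{Bethe equations} $\theta_v(m)=\log\lambda_v$, because the neighbors of $v$ are independent given $\sigma_v=0$. We will often use that
\begin{equation}\label{eq:upper}
m_v\le r_v\le e^{\theta_v(m)}\prod_{u\sim v}(1-m_u).
\end{equation}
The \emph{Bethe Hessian} is the symmetric matrix $\cH(m)$ given by
\[
\langle y,\cH(m)y\rangle=\|y\|^2+\sum_{uv\in E(H)}Q_{uv},\qquad Q_{uv}=\frac{\rho_{uv}^2y_u^2+2\rho_{uv}y_uy_v+\rho_{uv}^2y_v^2}{1-\rho_{uv}^2}.
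\]
Differentiation shows that the Jacobian of $\theta$ is $\Lambda^{-1/2}\cH(m)\Lambda^{-1/2}$, where $\Lambda=\operatorname{diag}(m_v(1-m_v))$. In particular, on a tree $\cH(m)$ is the inverse of the correlation matrix. Computing $2\times2$ determinants gives
\begin{equation}\label{eq:Q}
Q_{uv}\ge2\rho_{uv}y_uy_v\qquad\text{and}\qquad Q_{uv}\ge-\tfrac23y_u^2-\tfrac12\rho_{uv}^2y_v^2 .
\end{equation}

For typical $U$, call $m\in[0,p]^U$ \emph{balanced} if there is $\lambda'>0$ such that all but $ND^{-20}$ vertices satisfy
\begin{equation}\label{eq:balanced}
m_v>0,\qquad\theta_v(m)\le0,\qquad|\theta_v(m)-\log\lambda'|\le\eta .
\end{equation}

\begin{lemma}\label{lem:flat}
If $U$ is typical and $m$ is balanced, then $m_v\le6\log D/D$ for all but $ND^{-15}$ vertices $v$.
\end{lemma}

\begin{proof}
Let $B_*$ consist of the vertices that are irregular or violate~\eqref{eq:balanced}. Then $|B_*|\le2ND^{-20}$ and $|\Gamma[B_*]|\le ND^{-18}$. Call $v\notin B_*$ \emph{heavy} if $m_v>\eta^6$ and \emph{light} otherwise, and let $A$ be the set of heavy vertices. Put
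\[
h=q\sum_{v\in A}m_v,\qquad\ell=q\sum_{v\text{ light}}m_v,\qquad w_u=\prod_{v\in A,\ v\sim u}(1-m_v),
\]
and let $h_u$ and $\ell_u$ be the sums of $m_v$ over the heavy and the light neighbors of $u$. By~\eqref{eq:upper},
\begin{equation}\label{eq:heavy}
\sum_{u\sim v}m_u\le6\gamma\log D\qquad(v\in A).
\end{equation}

\step{Step 1: the heavy mass is below $\log D$.}
Let $Z$ contain each $v\in A$ independently with probability $m_v/p$. By~\eqref{eq:heavy}, $\E e(Z)\le7\gamma\log D\cdot\E|Z|$. Taking expectations in (T4) gives $(1-7\eps^2)\E|Z|\le\lceil(2+\eps)q^{-1}\log D\rceil$. Since $h=pq\,\E|Z|$ and $p=\frac12-2\eps$, we get
\begin{equation}\label{eq:h}
h\le(1-3\eps)\log D .
\end{equation}

\step{Step 2: the light field is nearly constant.}
Integrating (T2) over the level sets $Y=\{u\text{ light}:m_u>s\}$, $0\le s\le\eta^6$, gives
\[
\Bigl|\sum_{v\in X}(\ell_v-\ell)\Bigr|\le\eta(\ell+1)|X|+\eta^{-4}\ell/q\qquad\text{for all }X.
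\]
So at most $2\eta^{-5}/q$ vertices have $|\ell_v-\ell|>2\eta(\ell+1)$. Let $X$ be the union of these vertices, $\Gamma[B_*]$, and $A$. Then $|X|\le\eta^{-7}/q$ by~\eqref{eq:h}, and the light vertices of $X$ contribute at most $3\eta$ to $\ell$. Outside $X$ we have $m_v\le e^{-\ell_v}$. Hence $\ell\le3\eta+De^{1-(1-2\eta)\ell}$, and so $\ell\le2\log D$.

Put $\alpha=\lambda'e^{-\ell}$. A vertex $u\notin X$ is light, so $\log(1-\frac{m_v}{1-m_u})=(1+O(\eta^6))\log(1-m_v)$ for $v\sim u$. From~\eqref{eq:upper} and~\eqref{eq:balanced} we get, for $u\notin X$,
\begin{equation}\label{eq:light}
m_u\le(1+O(\eta\log D))\alpha w_u,\qquad\text{and}\qquad m_u=(1+O(\eta\log D))\alpha w_u\ \text{ if }w_u\ge D^{-3}.
\end{equation}

\step{Step 3: $h\le\eta^{13}$.}
Suppose not. Let $T$ contain each $v\in A$ independently with probability $m_v$, and let $P_u\le2w_uh_u$ be the probability that $u$ has exactly one neighbor in $T$. The variable $q|T|$ has mean $h$ and variance at most $qh=o(1)$. So~\eqref{eq:h} and (T5) give
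\[
\sum_uw_u=\E n_0(T)\le3Ne^{-h},\qquad\sum_uP_u=\E n_1(T)\ge\tfrac12Nhe^{-h}.
\]
The vertices with $u\in X$ or $w_u<D^{-3}$ contribute at most $|X|+2ND^{-2}\le\frac14Nhe^{-h}$ to the second sum, because $he^{-h}\ge\eta^{13}D^{-1+3\eps}$. All other vertices have $m_uh_u\ge\alpha P_u/4$ by~\eqref{eq:light}. With~\eqref{eq:heavy} this gives
\[
\tfrac1{16}\alpha Nhe^{-h}\le\sum_um_uh_u=\sum_{v\in A}m_v\sum_{u\sim v}m_u\le\frac hq\cdot6\gamma\log D,
\]
that is, $\alpha De^{-h}\le96\gamma\log D$. By~\eqref{eq:light} it follows that $\ell\le3\eta+2\alpha q\sum_uw_u\le600\gamma\log D$. Also $\lambda'\ge\eta^6/2$, since a heavy vertex exists. But then $\alpha De^{-h}=\lambda'De^{-\ell-h}\ge\frac12D^{3\eps-606\gamma}\ge D^\eps$, a contradiction.

\step{Step 4: a first exceptional set.}
Now $|A|\le\eta^7/q$, so $Y=X\cup\Gamma(A)$ has size at most $3\eta^7N$. Outside $Y$ we have $m_u=(1+O(\eta\log D))\alpha$. Summing~\eqref{eq:light} gives $\ell=(1+O(\eta\log D))D\alpha+O(\eta)$, and therefore
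\begin{equation}\label{eq:alpha}
D\alpha\le3\log D,\qquad\lambda'e^{-D\alpha}=(1+O(\eta\log^2D))\alpha .
\end{equation}
By (T2), at most $4\eta^2/q$ vertices have more than $\eta D$ neighbors in $Y$. Let $B$ be their union with $B_*$. Then $|B|\le\eta/q$, and~\eqref{eq:upper} and~\eqref{eq:alpha} give $m_v\le(1+\sqrt\eta)\alpha$ for $v\notin B$.

\step{Step 5: shrinking the exceptional set.}
Suppose that $B\supseteq B_*$, that $ND^{-15}\le|B|\le\eta/q$, and that $m_v\le(1+\xi)\alpha$ outside $B$, where $\eta^{1/2}\le\xi\le\eta^{1/4}$. Call a neighbor $u$ of $v\in B$ \emph{private} if $u\notin B_*$ and $v$ is its only neighbor in $B$. By (T3) and (T5), the number of pairs $(v,u)$ with $v\in B$ and $u$ a non-private neighbor of $v$ is at most
\[
(1+\eta)D|B|+3ND^{-20}-(1-\eta)e^{-\eta}D|B|\le4\eta D|B|.
\]
So all but $5\sqrt\eta|B|$ vertices $v\in B$ lie outside $B_*$ and have at least $(1-2\sqrt\eta)D$ private neighbors. Fix such a $v$. Every private neighbor $u$ satisfies
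\[
r_{u\to v}:=\frac{m_u}{1-m_u-m_v}=e^{\theta_u(m)}\prod_{z\sim u,\ z\ne v}\Bigl(1-\frac{m_z}{1-m_u}\Bigr)\ge(1-O(\xi\log D))\alpha .
\]
The inequality is trivial if $m_u>\alpha$, and otherwise follows from the product formula and~\eqref{eq:alpha}. Hence
\[
m_v\le r_v=e^{\theta_v(m)}\prod_{u\sim v}(1+r_{u\to v})^{-1}\le(1+O(\xi\log^2D))\alpha .
\]
We may therefore replace $B$ by a superset of $B_*$ of size at most $5\sqrt\eta|B|$, at the cost of multiplying $\xi$ by $O(\log^2D)$. Starting from $\xi=\sqrt\eta$, after $O(1)$ rounds we have $|B|\le ND^{-15}$ and still $\xi\le\eta^{1/4}$. Outside $B$ we then have $m_v\le2\alpha\le6\log D/D$.
\end{proof}

The exceptional vertices are so few that the edges meeting them nearly form a forest. On forests, the hard-core model at these activities has bounded correlation matrix whatever the degrees~\cite{EHSV}. The next proof combines a version of that phenomenon with the expansion of the rest of the graph.

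\begin{lemma}\label{lem:hessian}
Let $U$ be typical and $m$ balanced. If $y$ is supported on $\{v:m_v>0,\ \theta_v(m)\le0\}$, then $\langle y,\cH(m)y\rangle\ge\|y\|^2/100$.
\end{lemma}

\begin{proof}
For $v$ in the support of $y$, inequality~\eqref{eq:upper} gives
\[
\sum_{u\sim v}\rho_{uv}^2\le\sum_{u\sim v}m_u\prod_{z\sim v,\ z\ne u}(1-m_z)\le\frac12\Bigl(1-\prod_{u\sim v}(1-2m_u)\Bigr)\le\frac12 .
\]
The middle inequality bounds the probability of exactly one success in independent trials by the probability of an odd number of successes.

Let $W$ consist of the vertices that are irregular or have $m_v>6\log D/D$. By Lemma~\ref{lem:flat} and (T3), $|\Gamma[W]|\le ND^{-12}$. By (T1) and the fractional form of Hall's theorem, each edge meeting $W$ can split a unit load between its endpoints so that no vertex receives more than $1.1$. Average the second bound in~\eqref{eq:Q} and its mirror image according to this split. The edges meeting $W$ then contribute at least $-(\frac23\cdot1.1+\frac14)\|y\|^2=-\frac{59}{60}\|y\|^2$.

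By the first bound in~\eqref{eq:Q}, the other edges contribute at least $\langle z,A_Hz\rangle$, where $A_H$ is the adjacency matrix and $z_v=\sqrt{r_v}\,y_v\one_{v\notin W}$. For $X,Y$ disjoint from $W$, the degree bound and (T2) give
\[
\bigl|e(X,Y)-q|X||Y|\bigr|\le2D\min\{|X|,\ |Y|,\ \eta(|X|+|Y|)\}.
\]
Let $x,x'\ge0$ vanish on $W$, and integrate this over $X=\{x>s\}$ and $Y=\{x'>t\}$. Use the first term of the minimum when $t\le\sqrt\eta s$, the second when $s\le\sqrt\eta t$, and the third otherwise. The result is
\[
|\langle x,(A_H-q\one\one^{\mathsf T})x'\rangle|\le2\sqrt\eta D(\|x\|^2+\|x'\|^2).
\]
Splitting $z$ into its positive and negative parts gives $\langle z,A_Hz\rangle\ge-8\sqrt\eta D\|z\|^2\ge-56\sqrt\eta\log D\,\|y\|^2$. The lemma follows because $D\ge D_0$.
\end{proof}

\subsection{There are no metastable states}

\begin{lemma}\label{lem:macro}
Let $\mu$ be the measure of a state with $U$ typical.
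\begin{enumerate}[(i)]
\item For each fixed $\xi>0$ and large $n$, every probability measure $\nu=f^2\mu$ has $\|m^\nu-m^\mu\|_1\le\xi n+C_\xi\cE(f)$.
\item If $m^*\in(0,\frac12)^U$ solves the Bethe equations, then $\|m^\mu-m^*\|_1=o(n)$.
\item $\|\Cov(\mu)\|=o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\err(m)=\frac1n\sum_v|\theta_v(m)-\log\lambda_v|$. We first show that
\begin{equation}\label{eq:stable}
\|m-m'\|_1\le Cn\,(\err(m)+\err(m'))^{1/4}\qquad\text{for all }m,m'\in[b,p]^U.
\end{equation}
We may assume that $\zeta=\err(m)+\err(m')$ is below a small constant. Let $B$ be the set of vertices at which either vector violates the Bethe equation by more than $\sqrt\zeta$. Then $|B|\le\sqrt\zeta n$, so $|\Gamma[B]|\le ND^{-20}$. Fix the coordinates in $B$ to be zero, and regard $\theta$ as a map from $\mathcal O=(0,\frac12)^{U\setminus B}$ to $\R^{U\setminus B}$. Let $\Theta$ be the set of vectors $\vartheta\in\R^{U\setminus B}$ whose entries are at most $\log\bar\lambda$ and whose entries outside $\Gamma[B]$ lie in some interval of length $2\eta$. This set is convex and closed under subtracting positive multiples of $\one$.

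Every $x\in\mathcal O$ with $\theta(x)\in\Theta$ satisfies
\begin{equation}\label{eq:proper}
e^{\theta_v(x)}(1-\bar\lambda)^\Delta\le\frac{x_v}{1-x_v}\le e^{\theta_v(x)}\le\bar\lambda .
\end{equation}
So $x$ is balanced, and by Lemma~\ref{lem:hessian} the Jacobian of $\theta$ at $x$ is at least $I/25$. By~\eqref{eq:proper}, compact subsets of $\Theta$ have compact preimages. The inverse function theorem now shows that every path in $\Theta$ lifts uniquely from any preimage of its starting point. Two distinct preimages of $\vartheta\in\Theta$ would lift along $\vartheta-s\one$, $s\ge0$, to two distinct points with the same image in the box $(0,\frac1{4\Delta})^{U\setminus B}$. This is impossible: the Jacobian is positive definite on that convex box by~\eqref{eq:Q}, so $\theta$ is injective there. Hence preimages are unique.

Let $x,x'$ be the restrictions of $m,m'$ to $U\setminus B$. Zeroing the coordinates in $B$ can only lower $\theta_v$, and does not change it outside $\Gamma[B]$. So $\theta(x),\theta(x')\in\Theta$ and $\|\theta(x)-\theta(x')\|^2\le C\sqrt\zeta n$. Lifting the segment between them gives $\|x-x'\|\le25\|\theta(x)-\theta(x')\|$, and~\eqref{eq:stable} follows.

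Next we extract approximate solutions from $\nu$. Let $\cF_{v,R}$ be generated by the spins outside $\ball(v,R)$, and put $m_v^R=\mu(\sigma_v=1\mid\cF_{v,R})$. For $R\ge1$ this defines a random vector $m^R\in[b,p]^U$. Fix a large $R_0$, and let $\nu_v$ be obtained from $\nu$ by resampling $\ball(v,R_0+2)$ according to $\mu$. With $\bar f=\E_\mu[f\mid\cF_{v,R_0+2}]$, the Poincar\'e inequality on a set of bounded size gives
\begin{equation}\label{eq:tv}
d_{\mathrm{TV}}(\nu,\nu_v)\le\E_\mu|f^2-\bar f^2|\le2\|f-\bar f\|\le C_{R_0}\Bigl(\sum_{u\in\ball(v,R_0+2)}\cE_u(f)\Bigr)^{1/2}.
\end{equation}
For $u\in\Gamma[v]$, the sequence $(m_u^R)_{1\le R\le R_0+1}$ is a backward martingale under $\nu_v$. For $2\le R\le R_0$ put $\tilde m_u^R=\mu(\sigma_u=1\mid\cF_{v,R})\in[b,p]$. Since $\cF_{u,R+1}\subseteq\cF_{v,R}\subseteq\cF_{u,R-1}$,
\[
\sum_{R=2}^{R_0}\E_{\nu_v}(\tilde m_u^R-m_u^R)^2\le4\sum_{R=2}^{R_0}\E_{\nu_v}(m_u^{R-1}-m_u^{R+1})^2\le8 .
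\]
For all but $\sqrt n$ vertices $v$ the ball $\ball(v,R_0+2)$ is a tree, and then $\theta_v(\tilde m^R)=\log\lambda_v$ exactly. The function $\theta_v$ is Lipschitz on $[b,p]^{\Gamma[v]}$. Take $R$ uniform in $\{2,\dots,R_0\}$ and sum over $v$, using~\eqref{eq:tv}. This gives
\[
\E_\nu\err(m^R)\le CR_0^{-1/2}+C_{R_0}\sqrt{\cE(f)/n}+o(1),\qquad\|\E_\nu m^R-m^\nu\|_1\le C_{R_0}\sqrt{n\cE(f)} .
\]
The same bounds hold for $\mu$, with $f=1$. Applying~\eqref{eq:stable} to independent copies of $m^R$ under $\nu$ and $\mu$, and taking $R_0$ large in terms of $\xi$, proves (i). Applying it to $m^R$ under $\mu$ and to $m^*$, which lies in $[b,p]^U$ by~\eqref{eq:proper}, proves (ii).

For (iii), let $\|y\|_\infty\le1$ and $|s|\le1$. The density $f^2\propto e^{s\langle y,\sigma\rangle}$ has $\cE(f)\le s^2n$. By (i), the derivative of $s\mapsto\log\E_\mu e^{s\langle y,\sigma-m^\mu\rangle}$ is at most $2\xi n$ in absolute value for $|s|\le s_0(\xi)$. So $|\langle y,\sigma-m^\mu\rangle|>3\xi n$ with probability at most $2e^{-s_0\xi n}$. As $\xi$ is arbitrary, $\Sigma=\Cov(\mu)$ satisfies $\langle y,\Sigma y\rangle=o(n^2)$ uniformly in $y$. Hence $\|\Sigma\|^2\le\operatorname{tr}\Sigma^2=\E_\mu\langle\sigma-m^\mu,\Sigma(\sigma-m^\mu)\rangle=o(n^2)$.
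\end{proof}

\subsection{From a Poincar\'e inequality to a covariance bound}

The point of the next lemma is that $K$ does not depend on $C_1$.

\begin{lemma}\label{lem:bethe}
Let $K=400$ and fix any $C_1\ge1$. Let $\mu$ be the measure of a state with $U$ typical, and suppose that
\begin{equation}\label{eq:wpi}
\Var_\mu f\le C_1\bigl(\cE(f)+n^{-2}\|f\|_\infty^2\bigr)\qquad\text{for all }f .
\end{equation}
If $n$ is large enough in terms of $C_1$, then $\|\Cov(\mu)\|\le K$.
\end{lemma}

\begin{proof}
Let $\mu^{-v}$ be the model with the vertex $v$ deleted. Then $\mu^{-v}\le2\mu$, and the law of $\sigma\setminus\{v\}$ under $\mu$ is at most $2\mu^{-v}$. Applying~\eqref{eq:wpi} to $f(\sigma\setminus\{v\})$ shows that $\mu^{-v}$ satisfies~\eqref{eq:wpi} with constant $4C_1$. Consequently Step~1 below remains valid after deleting two vertices from $H$. Steps~2 and~3 remain valid after deleting one vertex, whose marginal we then set to zero. Write $F_z=\sum_xz_x\sigma_x$ and $m=m^\mu$.

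\step{Step 1: local approximation.}
We claim that for each $\xi>0$ there is a polynomial $P$ with $P(0)=0$, depending only on $\xi,C_1,\Delta$, such that for large $n$
\begin{equation}\label{eq:poly}
\|F_z-\E_\mu F_z-P(L)F_z\|\le\xi\|z\|\qquad\text{for all }z .
\end{equation}
The operator $L_v$ kills functions that do not depend on $\sigma_v$, adds at most $\Delta$ variables to any other function, and at most doubles the sup norm. So $L^j\sigma_x$ depends only on the spins in $\ball(x,j)$, and $\|L^j\sigma_x\|_\infty\le(2\Delta)^jj!$. For $j\ge1$ it is orthogonal to every function $\phi$ of the spins outside $\ball(x,j)$, because each term of the Dirichlet form of the pair $L^{j-1}\sigma_x,\phi$ vanishes.

Let $\|z\|=1$. It follows that $|\langle F_z,L^jF_z\rangle_\mu|\le(2\Delta(\Delta+1))^jj!$ for $j\ge1$, while~\eqref{eq:wpi} gives $\Var F_z\le2C_1$. So the spectral measure $\omega$ of $F_z-\E_\mu F_z$ with respect to $-L$ has $\int e^{2cx}\,d\omega\le3C_1$ for some $c=c(\Delta)>0$. Applying~\eqref{eq:wpi} along the semigroup gives
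\[
\int e^{-2sx}\,d\omega=\Var(e^{sL}F_z)\le2C_1e^{-2s/C_1}+C_1/n .
\]
Polynomial multiples of $e^{-cx}$ are dense in $C_0[0,\infty)$. So for any $s,\xi'>0$ there is a polynomial $P_0$ with $|P_0(x)-e^{-sx}|\le\xi'e^{cx}$ for $x\ge0$. Then $P(x)=P_0(0)-P_0(-x)$ satisfies $|1-P(-x)|\le e^{-sx}+2\xi'e^{cx}$ for $x\ge0$. Taking $s$ large and $\xi'$ small proves~\eqref{eq:poly}.

\step{Step 2: the local law.}
For an induced subtree $\cT$ of $H$, let $\pi_\cT$ be the tree-indexed Markov chain with the same vertex and edge marginals as $\mu$. It is a hard-core model on $\cT$, and these chains are consistent under restriction to subtrees. Call $x$ \emph{tree-like} if $\ball(x,g)$ is a tree. We claim that if $x$ is tree-like and $\cT$ lies within bounded distance of $x$, then the law of $\sigma_\cT$ under $\mu$ is within $o(1)$ of $\pi_\cT$.

Let $u$ be a leaf of $\cT$ with neighbor $v\in\cT$. In $H-v$, the distance from $u$ to $\cT\setminus\{u,v\}$ tends to infinity. Apply~\eqref{eq:poly} to $\sigma_u$ under $\mu^{-v}$, with $\xi$ arbitrarily small. By the orthogonality noted in Step~1, $\sigma_u$ has covariance $o(1)$ with every bounded function of $\sigma_{\cT\setminus\{u,v\}}$, conditionally on $\sigma_v=0$. Conditionally on $\sigma_v=1$, the spin $\sigma_u$ is constant. The claim follows by induction on $|\cT|$.

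Since $m_v=\lambda_v\,\mu(\sigma\cap\Gamma[v]=\emptyset)$, the claim gives $\theta_v(m)=\log\lambda_v+o(1)<0$ for every $v$ within bounded distance of a tree-like vertex. In particular $m$ is balanced, with $\lambda'=\lambda e^{-t}$.

\step{Step 3: vectors supported on tree-like vertices.}
Let $z$ be such a vector, with $\|z\|=1$. Take $P$ from Step~1 with $\xi=0.1$, and let $R=\deg P$. Put
\[
\psi_x=P(L)\sigma_x,\qquad\hat\sigma_v=\frac{\sigma_v-m_v}{\sqrt{m_v(1-m_v)}},\qquad y_v^x=\langle\psi_x,\hat\sigma_v\rangle_\mu,\qquad\psi=\sum_xz_x\psi_x,\qquad y=\sum_xz_xy^x .
\]
The function $\psi_x$ is bounded, has mean zero, and depends only on $\ball(x,R)$. It is orthogonal to all functions of the other spins, so $y^x$ is supported on $\ball(x,R)$. We prove the Bessel-type inequality
\begin{equation}\label{eq:bessel}
\|\psi\|^2\ge\langle y,\cH(m)y\rangle-o(1).
\end{equation}

For an induced subtree $J$ with $|J|\ge2$, let $W_J\subseteq L^2(\pi_J)$ be the space of functions orthogonal to every function of a proper subtree of $J$. For every induced subtree $\cT$ there is an orthogonal decomposition
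\begin{equation}\label{eq:hoeffding}
L^2(\pi_\cT)=\{\text{affine functions}\}\oplus\bigoplus_{J\subseteq\cT}W_J .
\end{equation}
Indeed, these spaces span, by induction on $|\cT|$. If $J,J'$ are subtrees with $J\not\subseteq J'$, then by the Markov property the conditional expectation of a function of $\sigma_{J'}$ given $\sigma_J$ depends only on $J\cap J'$, or on a single vertex of $J$ when $J\cap J'=\emptyset$. So every function of $\sigma_{J'}$ is orthogonal to $W_J$, which proves orthogonality.

Let $\psi_{x,J}$ be the component of $\psi_x$ in $W_J$. It does not depend on the ambient tree, and it is zero unless $J\subseteq\ball(x,R)$. Let $x,x'$ be tree-like vertices at distance at most $2R+1$, and take $\cT=\ball(x,3R+2)$. The Gram matrix of $(\hat\sigma_v)_{v\in\cT}$ under $\pi_\cT$ is the inverse of the Bethe Hessian of $\cT$. That Hessian agrees with $\cH(m)$ on $\ball(x,R)\cup\ball(x',R)$. Step~2 and~\eqref{eq:hoeffding} therefore give
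\[
\langle\psi_x,\psi_{x'}\rangle_\mu=\langle y^x,\cH(m)y^{x'}\rangle+\sum_J\langle\psi_{x,J},\psi_{x',J}\rangle_{\pi_J}+o(1).
\]
If the distance between $x$ and $x'$ exceeds $2R+1$, this identity holds without the error term, since everything in it vanishes. Multiply by $z_xz_{x'}$ and sum. Each $x$ occurs in boundedly many error terms, so the total error is $o(1)$. The terms indexed by $J$ add up to $\sum_J\|\sum_xz_x\psi_{x,J}\|_{\pi_J}^2\ge0$. This proves~\eqref{eq:bessel}.

Lemma~\ref{lem:hessian} applies to $y$ by Step~2, so $\|y\|\le10\|\psi\|+o(1)$. Let $s^2=\Var F_z$. By~\eqref{eq:poly},
\[
s^2-0.1s\le\Cov(F_z,\psi)=\sum_vz_v\sqrt{m_v(1-m_v)}\,y_v\le\tfrac12\|y\|\le5(s+0.1)+o(1),
\]
and so $s\le6$.

\step{Step 4: short cycles.}
If $x$ is not tree-like, then $\ball(x,g)$ contains exactly one cycle. Group these vertices according to that cycle. Since $G$ is sparse, different groups are at distance more than $g$. Write a unit vector as $z=z^0+\sum_{i\ge1}z^i$, with $z^0$ supported on the tree-like vertices and $z^i$ on the $i$th group. Deleting a vertex $w$ of the $i$th cycle makes all remaining vertices of that group tree-like. Step~3 for $\mu^{-w}$ and the comparison at the start of the proof give
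\[
\sqrt{\Var_\mu F_{z^i}}\le(\tfrac12+6\sqrt2)\|z^i\|\le9\|z^i\| .
\]
The functions $P(L)F_{z^i}$, $i\ge1$, are pairwise orthogonal. Using~\eqref{eq:poly} twice shows that $\sum_{i\ge1}F_{z^i}$ has standard deviation at most $9.2$. Hence $\Var_\mu F_z\le(6+9.2)^2\le K$.
\end{proof}

\subsection{The localization process stays typical}\label{sec:random}

\begin{lemma}\label{lem:typical}
There is $\kappa=\kappa(\Delta,\lambda)>0$ such that, with high probability, $G$ is sparse and $\beta^0(V,0)\le e^{-\kappa n}$.
\end{lemma}

\begin{proof}
We use the configuration model, which is simple with probability bounded away from zero. Put $\alpha_1=(\log\Delta-\frac12\log\log\Delta)/\Delta$. Most of the work is to show that, for all $S\subseteq\sigma\subseteq V$ with $|\sigma|\le\alpha_1n$,
\begin{equation}\label{eq:planted}
\P\bigl(G\text{ is simple and sparse, and }U=V\setminus\Gamma[S]\text{ is not typical}\bigm|e(\sigma)=0\bigr)\le e^{-cn}.
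\end{equation}
In proving this we freely discard events of probability $e^{-cn}$.

Reveal the partners of the half-edges at $S$. They form a uniformly random subset of the half-edges outside $\sigma$, so Azuma's inequality gives $N=|U|\ge\frac12ne^{-\Delta|S|/n}\ge n/\Delta$. There remain $M=\Delta(n-2|S|)$ half-edges, including all those at $U$. Put $I=\sigma\setminus S\subseteq U$, $q=\Delta^2/M$ and $D=qN$. Then
\[
2\Delta\ge D\ge\tfrac12e^{\Delta|I|/n}\sqrt{\log\Delta},\qquad\text{so}\qquad D\ge D_0\quad\text{and}\quad q|I|\le1.1\log D .
\]
The remaining matching is uniform subject to $e(I)=0$. We can generate it by pairing the half-edges at $I$, one at a time, with uniformly random free half-edges outside $I$, and then pairing the rest uniformly in any order.

\step{Property \textup{(T3)}.}
The degree in $G[U]$ of any vertex is, up to $o(1)$ in total variation, binomial with mean $D+O(\log D)$. So the sum in (T3) has mean at most $Ne^{-\Omega(\eta^2D)}+o(n)$. Exchanging two half-edges outside $I$ changes the sum by at most $C$, so Azuma's inequality gives (T3).

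\step{Properties \textup{(T1)}, \textup{(T2)} and \textup{(T4)}.}
Let $k_1=\lceil\eta^{-3}/q\rceil$. For $Z\subseteq U$ with $|Z|\le3k_1$ put $\bar e(Z)=q(|Z|^2-|Z\cap I|^2)/2$. Expose the half-edges at $I$ and then those at $Z\setminus I$. This writes $e(Z)$ as a sum of indicators; let $\Xi$ be the sum of their conditional means. The usual exponential supermartingales give
\begin{equation}\label{eq:poisson}
\P(e(Z)\ge j,\ \Xi\le x)\le e^{-x}(ex/j)^j\quad(j\ge x),\qquad\P(e(Z)\le j,\ \Xi\ge x)\le e^{-x}(ex/j)^j\quad(j\le x).
\end{equation}
The exposure uses an $O(\eta^{-3}/\Delta)$ fraction of the half-edges, so $\Xi\le(1+\eta^2)\bar e(Z)$ always. The union bound~\eqref{eq:sparse}, with $N,D$ in place of $n,\Delta$, gives (T1) for $|Z|\ge n\Delta^{-12}$. Smaller sets are covered by the sparsity of $G$. Next,
\begin{equation}\label{eq:crude}
e(Z)\le10\eta^{-3}|Z|\qquad\text{whenever }|Z|\le3k_1 .
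\end{equation}
For $|Z|\le ND^{-12}$ this follows from (T1). For each larger size $k$, there are at most $D^{13k}$ sets and each fails with probability at most $2^{-10\eta^{-3}k}$.

Now let $|Z|\le2k_1$. Consider a pair of half-edges at $Z$, not both at $I$, neither of which ends up in an edge inside $Z\cup I$. When the first is exposed, the second is an available partner, so the pair contributes at least $1/M$ to $\Xi$. On the event~\eqref{eq:crude} we therefore have
\[
\Xi\ge\bar e(Z)-(2e(Z\cup I)+1)\Delta|Z|/M\ge\bar e(Z)-1/q .
\]
By~\eqref{eq:poisson}, the bound $|e(Z)-q|Z|^2/2|\le\eta qk_1^2/4$ then fails with probability $e^{-\Omega(k_1/\eta)}$. There are at most $D^{2k_1}$ such sets $Z$, so it holds for all of them. The identity
\[
e(X,Y)=e(X\cup Y)+e(X\cap Y)-e(X\setminus Y)-e(Y\setminus X)
\]
gives $|e(X,Y)-q|X||Y||\le\eta q|X||Y|$ when $|X|=|Y|=k_1$. Averaging over subsets extends this to $|X|,|Y|\ge k_1$. If $|X|<k_1\le|Y|$, then both $e(X,Y)$ and $q|X||Y|$ are at most $2qk_1|Y|\le\eta^{-4}|Y|$. If both sets are smaller than $k_1$, use $e(X,Y)\le2e(X\cup Y)$ and~\eqref{eq:crude}. This proves (T2).

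For (T4), let $|Z|=k=\lceil(2+\eps)q^{-1}\log D\rceil$ and $i=|Z\setminus I|\ge0.45k$. Then $\bar e(Z)-1/q\ge(1+\eps/3)i\log D$. By~\eqref{eq:poisson}, the probability that~\eqref{eq:crude} holds and $e(Z)\le\eps^2k\log D$ is at most $D^{-(1+\eps/4)i}$. For each $i$ there are at most $2^{|I|}\binom Ni\le D^i$ such sets. So every $k$-set spans at least $\eps^2k\log D$ edges. Packing disjoint $k$-sets into an arbitrary set gives (T4).

\step{Property \textup{(T5)}.}
Fix $T$ in the stated range. The variable $e(T\setminus I,I)$ is hypergeometric with mean at most $2|T|\log D$, so it exceeds $\eta^{-3}|T|$ with probability at most $2^{-\eta^{-3}|T|}$. Condition on the pairs inside $T\cup I$. By this bound and~\eqref{eq:crude}, we may assume that $(1-O(\eta^2))\Delta|T|$ half-edges at $T$ remain. Their partners form a uniformly random set of that size among the half-edges outside $T\cup I$.

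At the cost of a factor $M+1$ in probability, we may instead select these half-edges independently, each with the corresponding probability $(1+O(\eta^2))q|T|/\Delta$. The vertices of $U\setminus(T\cup I)$ are then independent. Each receives exactly $j\in\{0,1\}$ edges from $T$ with probability $(1+O(\eta^2\log D))(q|T|)^je^{-q|T|}$. Moreover $Ne^{-q|T|}\ge D^{2\eps}/q$, while $|T\cup I|\le3q^{-1}\log D$. Chernoff's bound shows that (T5) fails for $T$ with probability at most $(M+1)e^{-D^\eps|T|}$. There are at most $D^{16|T|}$ sets of size $|T|$, so a union bound completes the proof of~\eqref{eq:planted}.

\step{Removing the planting.}
By Stirling's formula, the independent sets of size $xn$ have expected total weight $e^{n\Phi_\lambda(x)+o(n)}$, where
\[
\Phi_\lambda(x)=x\log(\lambda/x)+(\Delta-1)(1-x)\log(1-x)-\tfrac\Delta2(1-2x)\log(1-2x).
\]
Its derivative is $\log\lambda-\theta_v(x\one)$, with $\theta$ computed in $G$. So $\Phi_\lambda$ is strictly concave, and its maximizer $\alpha_\lambda$ gives a constant solution of the Bethe equations on $G$. By~\eqref{eq:upper}, $\alpha_\lambda e^{\Delta\alpha_\lambda}\le1$, so $\alpha_\lambda<\alpha_1$.

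The case $\sigma=\emptyset$ of~\eqref{eq:planted} shows that $V$ is typical with high probability. On that event, Lemma~\ref{lem:macro}(ii) gives $\E_{\mu_{G,x}}|\sigma|=\alpha_xn+o(n)$ for each fixed activity $x\le\lambda$. By bounded convergence,
\begin{equation}\label{eq:free}
\frac1n\log Z_G(\lambda)=\int_0^\lambda\frac{\E_{\mu_{G,x}}|\sigma|}{nx}\,dx=\int_0^\lambda\frac{\alpha_x}x\,dx+o(1)=\Phi_\lambda(\alpha_\lambda)+o(1).
\end{equation}
The localization process reveals $\sigma$ in a uniformly random order, so
\[
Z_G(\lambda)\,\beta^0(V,0)\le\sum_{\sigma:\,e(\sigma)=0}\lambda^{|\sigma|}\sum_{S\subseteq\sigma}\binom{|\sigma|}{|S|}^{-1}\one\{V\setminus\Gamma[S]\text{ is not typical}\}.
\]
Take expectations on the event that $G$ is simple and sparse. Use~\eqref{eq:planted} when $|\sigma|\le\alpha_1n$, and $\Phi_\lambda(\alpha_1)<\Phi_\lambda(\alpha_\lambda)$ for larger sets. The expectation is at most $e^{n\Phi_\lambda(\alpha_\lambda)-cn}$. Markov's inequality and~\eqref{eq:free} finish the proof.
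\end{proof}

\subsection{The bootstrap}

We recall how variance and entropy evolve under localization~\cite{CE}. Start the process at time $t$. A vertex $v\in U_s$ is revealed at rate $m_v^{\mu_s}\ge b$, and the martingale $\E_{\mu_s}f$ then jumps by $\Cov_{\mu_s}(f,\sigma_v)/m_v^{\mu_s}$. Hence, for every stopping time $\tau\in[t,t_*]$,
\begin{align}
\Var_{\mu_t}f-\E\Var_{\mu_\tau}f&\le\frac1b\,\E\int_t^\tau\sum_{v\in U_s}\Cov_{\mu_s}(f,\sigma_v)^2\,ds,\label{eq:var}\\
\Ent_{\mu_t}(f^2)-\E\Ent_{\mu_\tau}(f^2)&\le\frac1b\,\E\int_t^\tau\E_{\mu_s}[f^2]\,\|m^{\nu_s}-m^{\mu_s}\|^2\,ds,\label{eq:ent}
\end{align}
where $\nu_s\propto f^2\mu_s$. The second bound uses $x\log(x/y)-x+y\le(x-y)^2/y$. The Dirichlet form of $\mu_s$ involves only the unrevealed vertices, so $\E\,\cE_{\mu_s}(f)\le\cE_{\mu_t}(f)$.

At time $t_*$ we use a standard fact. A hard-core model on a graph of maximum degree at most $\Delta$, with activities in $[\lambda_0,1/(2\Delta)]$, satisfies log-Sobolev and Poincar\'e inequalities for $\cE$ with constants depending only on $\Delta$ and $\lambda_0$. This is the regime of Dobrushin's condition; see~\cite{CLV,BCCPSV}.

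\begin{lemma}\label{lem:bootstrap}
For every fixed $\kappa>0$ and all large $n$, every state with $\beta^a(U,t)\le e^{-\kappa n}$ has $\|\Cov(\mu^a_{U,t})\|\le K$.
\end{lemma}

\begin{proof}
For $t=t_*$ this follows from Lemma~\ref{lem:bethe}. Suppose that it holds, for every $\kappa$, at all times $t\ge t_1$. We extend it to all times $t\ge t_0=\max\{0,t_1-b/(4K)\}$. Boundedly many such steps prove the lemma.

\step{A weaker bound.}
Suppose that $t\in[t_0,t_1]$ and $\beta^a(U,t)\le e^{-2\kappa n/3}$. Run the process until time $t_1$ or until $U_s$ is not typical, and call this stopping time $\tau$. Let $X_s=\|\Cov(\mu_s)\|\le n$. Applying~\eqref{eq:var} from time $s$, to the linear function given by a top eigenvector, shows that on $\{s<\tau\}$
\[
X_s\le\E_s\Bigl[X_\tau+\frac1b\int_s^\tau X_u^2\,du\Bigr],
\]
where $\E_s$ conditions on the history up to time $s$. Put $k(s)=K+4K^2(t_1-s)/b\in[K,2K]$ and $Y_s=(X_s-k(s))_+$. We have $X_u^2\le4K^2+2X_uY_u$, and $X_u=o(n)$ for $u<\tau$ by Lemma~\ref{lem:macro}(iii). So $y(s)=\E[Y_s\one_{s<\tau}]$ satisfies
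\[
y(s)\le\E Y_\tau+o(n)\int_s^{t_1}y(u)\,du,
\]
and Gr\"onwall's inequality gives $Y_t\le e^{o(n)}\E Y_\tau$. If $\beta^a(U_\tau,\tau)\le e^{-\kappa n/3}$, then $\tau=t_1$ and $Y_\tau=0$ by the induction hypothesis. By the supermartingale property, the opposite event has probability at most $e^{-\kappa n/3}$. Hence $Y_t=o(1)$. Together with the induction hypothesis, this shows that
\begin{equation}\label{eq:3K}
\|\Cov(\mu^a_{U,t})\|\le3K\qquad\text{whenever }t\ge t_0\text{ and }\beta^a(U,t)\le e^{-2\kappa n/3}.
\end{equation}

\step{Restoring the constant.}
Now let $t\ge t_0$ and $\beta^a(U,t)\le e^{-\kappa n}$. Run the process until time $t_*$ or until $\beta^a(U_s,s)>e^{-2\kappa n/3}$, and call this stopping time $\tau$. Then $\P(\tau<t_*)\le e^{-\kappa n/3}$. Before time $\tau$, the bound~\eqref{eq:3K} gives $\sum_v\Cov_{\mu_s}(f,\sigma_v)^2\le3K\Var_{\mu_s}f$ for every $f$. By~\eqref{eq:var}, applied between intermediate times, Gr\"onwall's inequality, and the Poincar\'e inequality at time $t_*$,
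\[
\Var_{\mu_t}f\le e^{3Kt_*/b}\,\E\Var_{\mu_\tau}f\le C\bigl(\cE_{\mu_t}(f)+e^{-\kappa n/3}\|f\|_\infty^2\bigr).
\]
Lemma~\ref{lem:bethe} now gives $\|\Cov(\mu^a_{U,t})\|\le K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}]
Let $G$ and $\kappa$ be as in Lemma~\ref{lem:typical}. Run the process from $(V,0,0)$ until time $t_*$ or until $\beta^0(U_s,s)>e^{-\kappa n/2}$, and call this stopping time $\tau$. The event $\mathcal B=\{\tau<t_*\}$ has probability at most $e^{-\kappa n/2}$.

Let $\eta_1=\min\{\eta_0,\kappa/8,1/K\}$, and let $s<\tau$. If $\|a\|_\infty\le\eta_1$, then $\mu^a_{U_s,s}\le e^{2\eta_1n}\mu^0_{U_s,s}$, and so $\beta^a(U_s,s)\le e^{-\kappa n/4}$. Lemma~\ref{lem:bootstrap} therefore bounds the Hessian of the log-Laplace transform of $\mu_s$ on this cube, which gives
\[
\log\E_{\mu_s}e^{\langle a,\sigma-m^{\mu_s}\rangle}\le K\|a\|^2/2\qquad(\|a\|_\infty\le\eta_1).
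\]
Taking $a=\eta_1(m^\nu-m^{\mu_s})$ in the variational formula for relative entropy gives $\mathrm{KL}(\nu\|\mu_s)\ge\frac{\eta_1}2\|m^\nu-m^{\mu_s}\|^2$ for every $\nu$. So the integrand in~\eqref{eq:ent} is at most $C\Ent_{\mu_s}(f^2)$, and Gr\"onwall's inequality gives $\Ent_\mu(f^2)\le C\,\E\Ent_{\mu_\tau}(f^2)$. Outside $\mathcal B$ we use the log-Sobolev inequality at time $t_*$. On $\mathcal B$ we use the trivial bound $\Ent_{\mu_\tau}(f^2)\le Cn\,\E_{\mu_\tau}f^2$. Thus
\begin{equation}\label{eq:defect}
\Ent_\mu(f^2)\le C\,\cE(f)+Cn\,\E[f(\sigma)^2\one_{\mathcal B}].
\end{equation}

It remains to remove the last term. Normalize so that $\E_\mu f^2=1$, and let $M=\E_{\mu_\tau}f^2$. The left side of~\eqref{eq:ent} equals $\E[M\log M]$. Since $U_s$ is typical before time $\tau$, Lemma~\ref{lem:macro}(i) gives, for every fixed $\xi>0$,
\[
\E[M\log M]\le b^{-1}t_*\bigl(\xi n+C_\xi\cE(f)\bigr).
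\]
The variational formula also gives
\[
\tfrac12\kappa n\,\E[f^2\one_{\mathcal B}]=\tfrac12\kappa n\,\E[M\one_{\mathcal B}]\le\E[M\log M]+\log\E e^{\kappa n\one_{\mathcal B}/2}\le\E[M\log M]+\log2 .
\]
Insert these bounds into~\eqref{eq:defect} and take $\xi$ small. By homogeneity,
\begin{equation}\label{eq:macroLSI}
\Ent_\mu(\phi^2)\le C\,\cE(\phi)+\tfrac18\kappa n\,\E_\mu\phi^2\qquad\text{for every }\phi .
\end{equation}
On the other hand, Jensen's inequality gives
\begin{equation}\label{eq:support}
\Ent_\mu(\phi^2)\ge\E_\mu\phi^2\cdot\log\bigl(1/\mu(\phi\ne0)\bigr).
\end{equation}
Apply both bounds to $\phi=(|f|-e^{\kappa n/8})_+$, which has $\mu(\phi\ne0)\le e^{-\kappa n/4}$ and $\cE(\phi)\le\cE(f)$. They give $n\,\E_\mu\phi^2\le C\cE(f)$. Since $f^2\le2\phi^2+2e^{\kappa n/4}$, we get $n\,\E[f^2\one_{\mathcal B}]\le C\cE(f)+o(1)$. So~\eqref{eq:defect} becomes
\begin{equation}\label{eq:almost}
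\Ent_\mu(f^2)\le C\,\cE(f)+o(1)\,\E_\mu f^2\qquad\text{for every }f .
\end{equation}

Subtract a median from $f$, and apply~\eqref{eq:support} and~\eqref{eq:almost} to the positive and negative parts. This gives $\Var_\mu f\le C\cE(f)$. Finally, Rothaus's inequality~\cite{Rot} states that $\Ent_\mu(f^2)\le\Ent_\mu((f-\E_\mu f)^2)+2\Var_\mu f$. Together with~\eqref{eq:almost} for $f-\E_\mu f$, it yields $\Ent_\mu(f^2)\le C\cE(f)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:slow}}

Put $p_0=(1+\delta)/(2+\delta)$, define $\zeta>0$ by $p_0=\frac12+2\zeta$, and let $\xi=\zeta^2/2$. Frieze and {\L}uczak~\cite{FL} proved that, with high probability, $G$ has chromatic number at most $(1+o_\Delta(1))\Delta/(2\log\Delta)$. Hence there is a deterministic integer $s=(2-o_\Delta(1))n\log\Delta/\Delta$ such that, with high probability, $G$ has two disjoint independent sets of size $s$. Put $k=\lceil(\frac12+\zeta)s\rceil$ and $j=\lceil\xi s\rceil$.

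\begin{lemma}\label{lem:block}
With high probability, for every independent set $S$ of size $s$ and every $T\subseteq S$ of size $k$, fewer than $j$ vertices outside $S$ have no neighbor in $T$.
\end{lemma}

\begin{proof}
In the configuration model, a given $s$-set $S$ is independent with probability at most $\exp(-\binom{\Delta s}2/(\Delta n))$. So the expected number of independent $s$-sets is at most $\Delta^{o_\Delta(1)s}$. Given that $S$ is independent, the partners of the half-edges at $T$ form a uniformly random subset of the half-edges outside $S$. They avoid a given $j$-set $J\subseteq V\setminus S$ with probability at most $e^{-\Delta kj/n}\le\Delta^{-(1+\zeta)j}$. For large $\Delta$ there are at most $(en/j)^j\le\Delta^j$ choices of $J$. The expected number of bad triples $(S,T,J)$ is therefore at most $\Delta^{o_\Delta(1)s}\,2^s\,\Delta^{-\zeta\xi s}$, which tends to zero when $\Delta$ is large.
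\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Let $S,S'$ be disjoint independent sets of size $s$. By Lemma~\ref{lem:block}, the independent sets with $|\sigma\cap S|=k$ have total weight at most $\binom sk\lambda^k(1+\lambda)^j$. The subsets of $S'$ show that those with $|\sigma\cap S|<k$ have weight at least $(1+\lambda)^s$. Since $\lambda/(1+\lambda)\ge p_0$, the subsets of $S$ show that those with $|\sigma\cap S|>k$ have weight at least $\frac12(1+\lambda)^s$.

It remains to bound $\binom sk\lambda^k(1+\lambda)^{j-s}$. This expression is decreasing in $\lambda\ge1+\delta$, because $k<p_0(s-j)$. At $\lambda=1+\delta$, Hoeffding's inequality gives
\[
\binom sk\lambda^k(1+\lambda)^{j-s}\le3^j\,\P(\mathrm{Bin}(s,p_0)=k)\le3^je^{-2\zeta^2s+O(1)}\le\tfrac12e^{-\zeta^2s}.
\]
Since $s\ge n\log\Delta/\Delta$, the theorem follows with $c=\zeta^2$.
\end{proof}

\end{document}
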